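\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Aa}{\tilde{\mathcal{A}}}
\newcommand{\Mm}{\tilde{\mathcal{M}}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hM}{\hat M}
\DeclareMathOperator{\dist}{dist}

\title{Global Arnold diffusion for generic Tonelli Hamiltonians on manifolds with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

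\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold with Gromov-hyperbolic fundamental group and first Betti number at least two, for instance a surface of genus at least two. We prove that a time-periodic Tonelli Hamiltonian on $T^*M$ becomes globally unstable after the addition of a $C^\infty$-generic potential. All the cohomology classes which do not minimize Mather's $\alpha$-function force each other, so that their Mather sets can be visited in any order, and there are orbits whose momentum tends to infinity. No proximity to an integrable, autonomous or hyperbolic system is assumed. This proves Mather's escape conjecture on these manifolds. The escaping orbits are obtained whenever $\pi_1(M)$ has a non-elementary hyperbolic quotient with infinite abelianization.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a time-periodic convex Hamiltonian on $T^*M$, the variational theory of Mather \cite{Mat91,Mat93} attaches compact invariant sets to every class in $H^1(M,\R)$. One of its main purposes is to construct orbits which travel between these sets. When $M$ is the circle, such orbits exist exactly when no invariant circle is in the way \cite{Mat91twist}, and by KAM theory these circles can survive all small perturbations. In higher dimension it has been expected since Arnold's example \cite{Arn64} that a typical system has no such barriers. In particular, Mather's escape conjecture \cite{Mat93} predicts that a generic system has an orbit going to infinity; see \cite{Du26} for recent work on this question for twist maps over tori.

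\medbreak
Bernard \cite{Ber08} encoded the problem in an equivalence relation $\dashv\vdash$ on $H^1(M,\R)$, the forcing relation, and gave two local criteria for it, the Mather and the Arnold mechanisms. Mandorino \cite{Man12} extended the relation and the first mechanism to polysystems, that is, to families of Hamiltonians iterated in arbitrary order. On the circle he determined the equivalence classes, in agreement with the results of Moeckel \cite{Moe02} and Le Calvez \cite{LeC07}. In higher dimension the criteria of \cite{Ber08,Man12} are conditions on Aubry and Ma\~n\'e sets, and the question is whether they, or others, are satisfied by a generic system.

\medbreak
To our knowledge, the existing proofs of generic diffusion for a single smooth Hamiltonian start from a model whose dynamics is understood. The model may be a priori unstable \cite{CY04,CY09}, a priori chaotic \cite{GT17}, or integrable \cite{BKZ16,KZ20,CX}. In Mather's acceleration theorem and its extensions \cite{BT99,DLS00,GL17} it is a geodesic flow with a transverse homoclinic orbit. The model supplies a normally hyperbolic cylinder, which is used both to locate the Aubry sets and to show that their homoclinic orbits are generically non-degenerate. For an arbitrary Tonelli Hamiltonian no such description of the Aubry sets is available.

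\medbreak
We show here that a hypothesis on the topology of $M$ can replace the model. If $\pi_1(M)$ is hyperbolic, then for an arbitrary Tonelli Hamiltonian and a generic potential we determine the forcing relation outside the set of minima of the $\alpha$-function, and we construct escaping orbits. Time-periodic Lagrangians on hyperbolic manifolds were studied by Boyland and Gol\'e \cite{BG99}, following Morse \cite{Mor24}. They found invariant sets of arbitrarily high speed which shadow the geodesic flow. Each of their orbits has bounded speed.

\subsection{Main results}

Let $M$ be a closed connected manifold and $\T=\R/\Z$. By a Tonelli Hamiltonian we mean a $C^2$ function $H(x,p,t)$ on $T^*M\times\T$, superlinear in $p$, with $\partial_p^2H>0$ and with a complete flow. As in \cite{BC08}, we always assume that the flow of $H-V$ is complete as well, for every $V\in C^\infty(M\times\T)$. This is automatic if $|\partial_tH|\le C(1+|H|)$. A property holds \emph{for generic $V$} if $H-V$ has it for all $V$ in a residual subset of $C^\infty(M\times\T)$; this is genericity in the sense of Ma\~n\'e. In the statements below, the function $\alpha$, the Aubry sets $\Aa(c)$, the Mather sets $\Mm(c)$ and the orbits are those of $H-V$.

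\begin{theorem}\label{thm:global}
Assume that $\pi_1(M)$ is Gromov-hyperbolic and $\dim H^1(M,\R)\ge2$. Let $H$ be a Tonelli Hamiltonian. Then, for generic $V$, all the classes in
\[
\mathcal U=\{c\in H^1(M,\R):\alpha(c)>\min\alpha\}
\]
force each other. In particular:
\begin{itemize}
\item[(i)] the graphs of any two closed one-forms with classes in $\mathcal U$ are joined by an orbit;
\item[(ii)] for all $c,c'\in\mathcal U$ there is a heteroclinic orbit from $\Aa(c)$ to $\Aa(c')$;
\item[(iii)] for every sequence $(c_i)_{i\in\Z}$ in $\mathcal U$ and all neighborhoods $U_i$ of $\Mm(c_i)$, some orbit visits the sets $U_i$ in the given order.
\end{itemize}
\end{theorem}

The complement of $\mathcal U$ is compact and convex. The theorem applies to all closed surfaces of negative Euler characteristic, and to all closed manifolds of negative curvature with first Betti number at least two. The connecting orbits are of course also polyorbits, in the sense of \cite{Man12}, of any family containing $H-V$.

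Less is needed for the escape to infinity. Recall that a hyperbolic group is non-elementary if it is not virtually cyclic.

\begin{theorem}\label{thm:escape}
Assume that $\pi_1(M)$ has a non-elementary hyperbolic quotient with infinite abelianization. Let $H$ be a Tonelli Hamiltonian. Then, for generic $V$, there is an orbit $(x(t),p(t))$ with $|p(t)|\to\infty$ as $t\to+\infty$.
\end{theorem}

This covers every manifold whose fundamental group maps onto the free group of rank two, such as the product of an orientable surface of genus at least two with any closed manifold. One may take $H=\frac12|p|^2$ for \emph{any} Riemannian metric.

Both theorems come from a local one. Let $\hM\to M$ be a normal covering with deck group $\Gamma$. Mather's function has an analogue $\hat\alpha\le\alpha$ on $\hM$, the critical value of the covering (Section \ref{sec:notation}). We call a class $c$ \emph{supercritical} if $\alpha(c)>\hat\alpha(c)$.

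\begin{theorem}\label{thm:local}
Assume that $\Gamma$ is non-elementary hyperbolic, and let $H$ be a Tonelli Hamiltonian. Then, for generic $V$, every supercritical class lies in the interior of its forcing class.
\end{theorem}

We do not treat the torus, nor the classes with $\alpha(c)=\hat\alpha(c)$. The word ``non-elementary'' cannot be removed, as the KAM circles of twist maps show.

\medbreak
The proof has two main ingredients. The first is the existence of a homoclinic orbit along which to diffuse. The homoclinic orbits used in \cite{Ber08} are minimizing in a finite covering, and there are none when the Aubry set is a single static class in all these coverings. We look instead for \emph{local} minimizers. By a theorem of Bernard and Contreras \cite{BC08}, each class has finitely many ergodic minimizing measures. We deduce that the curves of bounded action have a totally disconnected set of endpoints in the boundary of $\Gamma$. This is in the spirit of Ma\~n\'e's theorem that minimal sets of expansive homeomorphisms are zero-dimensional \cite{Mane79}. The action can then be minimized over an open and closed set of curves which avoids the Aubry set.

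The second ingredient is the non-degeneracy of these local minimizers, for all classes at once. In \cite{CY04} and the works which follow it, the corresponding step rests on a H\"older parametrization of the invariant circles in the cylinder. We use a random perturbation, and a version of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV87}. This step requires no information on the Aubry set.

\subsection{Structure of the paper}

Section \ref{sec:notation} fixes the notation and lists the known facts that we use. Section \ref{sec:forcing} introduces the forcing relation, with a control on the speed of the orbits. In Section \ref{sec:generic} we prove that, generically, local minimizers form totally disconnected sets away from the Aubry set. In Section \ref{sec:infinity} we construct local minimizers from the boundary of $\Gamma$. Section \ref{sec:mechanism} puts the Arnold mechanism in place and proves the three theorems.

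\section{Notation. Weak KAM theory}\label{sec:notation}

We fix a Riemannian metric on $M$ and put $d=\dim M$. Let $\pi\colon\hM\to M$ be a connected normal covering with deck group $\Gamma$, which is arbitrary until Section \ref{sec:infinity}. Objects on $M$ are lifted to $\hM$ without change of notation. We choose smooth closed one-forms representing the cohomology classes, linearly in the class, and write $c$ for both. Let $L$ be the Lagrangian of $H$, so that $L+V$ is the Lagrangian of $H-V$. We identify $TM\times\T$ with $T^*M\times\T$ by the Legendre transform.

\subsection{Curves and action}

A \emph{curve} is a piecewise $C^1$ map into $M$ or $\hM$, defined on an interval whose finite endpoints are integers. Its \emph{arcs} are its restrictions to compact intervals of this kind. Curves may be shifted by integer times and concatenated. The \emph{trace} of a curve is the set of the points $(\gamma(t),t)$, projected to $M\times\T$. A \emph{solution} is a solution of the Euler--Lagrange equation. We set
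\[
e_{c,E}(\gamma)=\int\bigl(L(\gamma,\dot\gamma,t)-c(\dot\gamma)+E\bigr)\,dt .
\]
Then $\alpha(c)$ is the least $E$ such that $e_{c,E}\ge0$ on all the closed curves of $M$. The function $\alpha$ is convex and superlinear. We define $\hat\alpha(c)$ in the same way with the closed curves of $\hM$. Writing $e_c=e_{c,\alpha(c)}$, we have
\begin{equation}\label{eq:super}
e_c(\gamma)\ge\bigl(\alpha(c)-\hat\alpha(c)\bigr)\,n
\quad\text{for every closed curve $\gamma$ in $\hM$ of duration $n$.}
\end{equation}

For $x,y\in M$, let $A^n_c(x,y)$ be the minimum of $e_{c,0}$ over the curves of duration $n$ from $x$ to $y$. For $x,y\in\hM$, let $a_c(x,y)$ be the minimum of $e_c$ over the curves of duration one from $x$ to $y$ in $\hM$. These minima are attained by solutions and are continuous in $(c,x,y)$. By superlinearity, $a_c(x,y)\ge\dist(x,y)-C$. Two elementary facts will be used repeatedly.

\smallbreak
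\emph{No corners.} The final momentum of a minimizer, minus $c$, is a superdifferential of the minimal action with respect to the final point, and symmetrically at the initial point. Hence, if the junction of two minimizers is a local minimum point of the sum of the two minimal actions, their concatenation is a solution.

\smallbreak
\emph{Bending.} If a curve has speed at most $S$, an endpoint can be moved by a small distance $\delta$ by modifying only the adjacent arc of duration one. Position, velocity and action change by at most $C\delta$. The constant depends only on $S$ and on bounds for $c$ and for the $C^1$ norm of $L$ on $\{|v|\le S+1\}$.

\subsection{Weak KAM theory}

The following facts can be found in \cite{Mat91,Mat93,Fat,Ber02} and \cite[Sections 3 and 4]{Ber08}. Fix $c$. The Peierls barrier is $h=\liminf_n\,(A^n_c+n\alpha(c))$, and
\begin{equation}\label{eq:peierls}
h=\lim_{N\to\infty}\ \lim_{N'\to\infty}\ \min_{N\le n\le N'}\bigl(A^n_c+n\alpha(c)\bigr),
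\end{equation}
both limits being uniform on $M\times M$.

\begin{itemize}
\item[(W1)] The Aubry set $\Aa(c)\subset TM\times\T$ is compact and invariant. It projects homeomorphically onto a set $\A(c)\subset M\times\T$, whose section at time $t$ is denoted by $\A_t(c)$. We have $\A_0(c)=\{x:h(x,x)=0\}$. The invariant probability measures on $\Aa(c)$ are the $c$-minimizing measures. The \emph{static classes} are the classes of the relation $h(x,y)+h(y,x)=0$ on $\A_0(c)$. They are compact, and each of them carries a minimizing measure.

\item[(W2)] The function $h$ satisfies the triangle inequality, and
\[
h(x,z)=\min_{y\in\A_0(c)}\{h(x,y)+h(y,z)\}.
\]
The functions $w=\min_{x\in Q}\{u(x)+h(x,\cdot)\}$, with $Q\subset M$ compact and $u$ continuous, are the \emph{$c$-weak KAM solutions}. Modulo constants they form a compact subset of $C(M)$. They satisfy $w=\min_{y\in\A_0(c)}\{w(y)+h(y,\cdot)\}$.

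\item[(W3)] For every curve $\gamma$ from $x$ to $x'$,
\[
h(y,x')\le h(y,x)+e_c(\gamma),\qquad h(x,y)\le e_c(\gamma)+h(x',y).
\]
Given $y$, every point is the end of a curve on $(-\infty,0]$ whose arcs give equality in the first inequality. It is also the origin of a curve on $[0,\infty)$ whose arcs give equality in the second. We call these curves \emph{calibrated rays}.

\item[(W4)] A curve in $M$ is \emph{semi-static} if each of its arcs minimizes $e_c$ among the curves of any duration with the same endpoints. A semi-static curve on a half-line has bounded speed, and its trace approaches $\A(c)$ at infinity. The points $\gamma(0)$, for $\gamma$ semi-static on $\R$, form the compact Ma\~n\'e set $\Nn_0(c)$. It contains every $x$ such that $h(y,x)+h(x,y')=h(y,y')$ for some $y,y'\in\A_0(c)$.

\item[(W5)] If there is only one static class, the semi-static curves on $\R$ are the solutions contained in $\Aa(c)$. Their arcs give equality in (W3).

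\item[(W6)] Suppose that the number of static classes is finite and at least two, and let $y\in\A_0(c)$. Then there is a heteroclinic orbit from the class of $y$ to another class (see also \cite{CP02}). Thus there are $y'\in\A_0(c)$ and points $x\notin\A_0(c)$, arbitrarily close to the class of $y$, with $h(y,x)+h(x,y')=h(y,y')$.
\end{itemize}

\begin{theorem}[Bernard and Contreras \cite{BC08}]\label{thm:BC}
For generic $V$, every class $c$ has at most $1+\dim H^1(M,\R)$ ergodic minimizing measures, and hence finitely many static classes.
\end{theorem}

\subsection{Totally disconnected sets}

In a totally disconnected compact metric space, disjoint closed sets are separated by a set which is open and closed. A countable union of totally disconnected compact subsets of a manifold is zero-dimensional, hence totally disconnected \cite[Chapter II]{HW41}.

\begin{lemma}\label{lem:top}
Let $Y$ and $Z$ be compact subsets of a manifold, and let $O$ be a neighborhood of $Y$ such that $(Z\cap O)\setminus Y$ is totally disconnected. Then $Y$ has a compact neighborhood in $O$ whose boundary does not meet $Z$.
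\end{lemma}

\begin{proof}
Let $f=\dist(\cdot,Y)$ and let $\delta>0$ be small. The set $Z\cap\{\delta\le f\le2\delta\}$ splits into two disjoint compact sets $Z_1\supset Z\cap\{f=\delta\}$ and $Z_2\supset Z\cap\{f=2\delta\}$. A sufficiently small closed neighborhood of $\{f\le\delta\}\cup Z_1$ has the required property.
\end{proof}

\section{The forcing relation and diffusion orbits}\label{sec:forcing}

A \emph{pseudograph} of class $c$ is a set
\[
\G_{c,u}=\{(x,c_x+du_x):du_x\text{ exists}\}\subset T^*M,
\]
where $u\colon M\to\R$ is semiconcave.

\begin{definition}
Let $\nu\ge0$. We write $c\vdash_\nu c'$ if there is $N\in\N$ with the following property. For every pseudograph $\G$ of class $c$ there is a pseudograph $\G'$ of class $c'$ such that each point of $\overline{\G'}$ is the end of an orbit segment which starts on $\G$ at time $0$, has duration in $\{1,\dots,N\}$, and has speed $|\dot x|\ge\nu$ throughout. We say that $c$ and $c'$ \emph{force each other}, and write $c\dashv\vdash c'$, if $c\vdash_0c'$ and $c'\vdash_0c$.
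\end{definition}

The relation $\dashv\vdash$ is the equivalence relation of \cite{Ber08}. Its equivalence classes are the \emph{forcing classes}.

\begin{proposition}[{\cite[Section 5]{Ber08}}]\label{prop:diffusion}
Conclusions (i), (ii) and (iii) of Theorem \ref{thm:global} hold for every set $\mathcal U$ contained in a forcing class.
\end{proposition}

The parameter $\nu$ serves to produce orbits which tend to infinity, rather than merely unbounded ones.

\begin{proposition}\label{prop:escape}
Suppose that $c_i\vdash_{\nu_i}c_{i+1}$ for all $i\ge0$, and that $\nu_i\to\infty$. Then the graph of every closed one-form of class $c_0$ contains a point whose orbit satisfies $|p(t)|\to\infty$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
Let $\G_0$ be the graph, and let $\G_1,\G_2,\dots$ and $N_0,N_1,\dots$ be given successively by the definition. Going backward from a point of $\G_k$, we find an orbit starting on $\G_0$ and integers $0=t_0<\dots<t_k$, with $t_{i+1}-t_i\le N_i$, such that the speed is at least $\nu_i$ on $[t_i,t_{i+1}]$. Along a subsequence of values of $k$, the initial points converge and each $t_i$ is eventually constant. The speed of the limit orbit tends to infinity, and so does its momentum.
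\end{proof}

We fix once and for all the speed which will appear later.

\begin{lemma}\label{lem:speed}
There is a function $\nu\colon\R\to[0,\infty)$, tending to infinity at $+\infty$, with the following property. Let $\gamma$ be a solution of duration two whose speed is less than $\nu(E)$ at some time. Let $\gamma'$ be the curve of duration one obtained by running along $\gamma$ twice as fast. Then $e_{c,E}(\gamma')\le e_{c,E}(\gamma)-4$ for every $c$.
\end{lemma}

\begin{proof}
If the speed is at most $R$ at some time, then by completeness it is bounded along $\gamma$ in terms of $R$. The integral of $c$ is the same on both curves, so $e_{c,E}(\gamma')-e_{c,E}(\gamma)\le C(R)-E$. This is at most $-4$ for $E$ large in terms of $R$.
\end{proof}

\section{Local minimizers of a generic Lagrangian}\label{sec:generic}

\subsection{Outline of Section \ref{sec:generic}}

We consider curves which minimize the action subject to an open constraint on a bounded time interval.

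\begin{definition}\label{def:local}
Let $S\ge1$ be an integer and let $O\subset\hM^{2S+1}$ be open. A curve $\zeta$ in $\hM$ \emph{passes through $O$} if its domain contains $[-S-1,S+1]$ and $(\zeta(n))_{|n|\le S}\in O$. A curve $\gamma\colon\R\to\hM$ passing through $O$ is a \emph{$(c,O)$-minimizer} if
\[
e_c(\gamma|_{[s,s']})\le e_c(\zeta)
\]
for all integers $s<-S$, $s'>S$, and all curves $\zeta$ of finite duration which pass through $O$ and whose endpoints project to $\pi\gamma(s)$ and $\pi\gamma(s')$. It is a \emph{local $c$-minimizer} if this holds for some $S$ and $O$.
\end{definition}

\begin{remark}\label{rem:local}
A $(c,O)$-minimizer has no corners, so it is a solution. Its \emph{tails}, which are the projections to $M$ of its restrictions to $t\le-S$ and to $t\ge S$, are semi-static. It remains a minimizer if the constraint is strengthened to one that it still satisfies, possibly with a larger $S$. Every lift of a semi-static curve on $\R$ is a local $c$-minimizer.
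\end{remark}

The section is devoted to the following statement.

\begin{proposition}\label{prop:generic}
For generic $V$, the set
\[
\{\pi\gamma(t_0):\gamma\text{ is a local $c$-minimizer}\}\setminus\A_{t_0}(c)
\]
is totally disconnected for every $c\in H^1(M,\R)$ and every rational $t_0$. In particular, $\Nn_0(c)\setminus\A_0(c)$ is totally disconnected.
\end{proposition}

In a single minimization problem, a random potential makes it very unlikely that many distinct curves are almost minimizing (Subsection \ref{sub:isolation}). We apply this twice (Subsection \ref{sub:random}). The first application shows that the tails of all the minimizers come close to a bounded number of closed curves, after a time which is polynomial in the precision. This leaves only polynomially many minimization problems to be considered, and the second application handles them simultaneously. Subsection \ref{sub:baire} contains the Baire argument.

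\subsection{An isolation lemma}\label{sub:isolation}

\begin{lemma}\label{lem:isolation}
Let $f$ and $w_1,\dots,w_n$ be bounded real functions on a set $\Cc$, with $w_j\ge0$. Let $\xi_1,\dots,\xi_n$ be independent and uniformly distributed in $[0,\eta]$, and put $f_\xi=f+\sum_j\xi_jw_j$. Let $k\ge2$ and $\delta,\theta>0$. Outside an event of probability at most
\[
n^k\Bigl(\frac{2\delta}{\theta\eta}\Bigr)^{k-1},
\]
there are no $\zeta_1,\dots,\zeta_k\in\Cc$ and indices $j_1,\dots,j_k$ such that, for all $i$ and all $l\ne i$,
\[
f_\xi(\zeta_i)\le\inf f_\xi+\delta,\qquad w_{j_i}(\zeta_i)\ge\theta,\qquad w_{j_l}(\zeta_i)=0 .
\]
\end{lemma}

\begin{proof}
Fix the indices $j_1,\dots,j_k$, which must be distinct, and condition on the other $\xi_j$. Let $F_i$ be the infimum of $f_\xi$ over the set where $w_{j_i}\ge\theta$ and $w_{j_l}=0$ for all $l\neq i$. We may assume that these sets are non-empty. Then $F_i$ depends only on $\xi_{j_i}$, and increases with slope at least $\theta$. The existence of the $\zeta_i$ implies $|F_i-F_1|\le\delta$ for all $i$. Given $\xi_{j_1}$, this confines each of the other $k-1$ variables to an interval of length $2\delta/\theta$.
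\end{proof}

\subsection{The random perturbation}\label{sub:random}

We fix the following \emph{data}: an integer $S\ge1$, a rational $t_0\in(-S,S)$, open sets $O'\Subset O\Subset\hM^{2S+1}$, and open sets $B'\Subset B\subset M\times\T$. A $(c,O)$-minimizer $\gamma$ of $L+V$ is \emph{admissible} if
\begin{itemize}
\item[-] its speed is at most $S$, and $(\gamma(n))_{|n|\le S}\in\overline{O'}$;
\item[-] $(\pi\gamma(t_0),t_0)\in\overline{B'}$, and the traces of its tails do not meet $B$.
\end{itemize}
Let $Z(V,c)\subset M$ be the set of the points $\pi\gamma(t_0)$, for $\gamma$ admissible.

\begin{lemma}\label{lem:dense}
Let $r\ge1$ and $\eps>0$. There is $V\in C^\infty(M\times\T)$ with $\|V\|_{C^r}<\eps$ such that, for all $\|c\|\le S$, the set $Z(V,c)$ contains no connected set of diameter at least $\eps$.
\end{lemma}

\begin{proof}
We may assume $\eps<1$. Put $b=1+\dim H^1(M,\R)$ and
\begin{gather*}
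m=d(b+2)+(b+1)(r+2d+2)+1,\\
k=b(md+1)+2d+2,\qquad J=(b+1)^2(4S+3)k .
\end{gather*}
We use two scales: $\sigma$ will be small and fixed, and then $\rho$ will tend to $0$. Constants denoted by $C$ depend on neither of them. For $\|V\|_{C^1}\le1$ and $\|c\|\le S$, the pairs $(c,\alpha(c))$ stay in a fixed compact subset $\Lambda$ of $\R^b$, and the bending constants are uniform.

Given a small scale $s$ and a time $t_*$, put $s'=s/(S+1)$. Choose an $s$-dense set $\{z_j\}\subset M$ with at most $Cs^{-d}$ points. Choose smooth functions $\varphi_j\colon M\times\T\to[0,1]$, with $\|\varphi_j\|_{C^r}\le Cs^{-r}$, which are equal to $1$ on $B(z_j,2s)\times[t_*,t_*+s']$ and vanish outside $B(z_j,3s)\times(t_*-2s',t_*+2s')$. For a curve of speed at most $S+1$:
\begin{itemize}
\item[(a)] each passage within $s$ of $z_j$, at a time congruent to $t_*$, contributes at least $s'$ to the integral of $\varphi_j$;
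\item[(b)] if $\varphi_j\neq0$ at a point of the trace, then the curve is within $5s$ of $z_j$ at the nearest time congruent to $t_*$.
\end{itemize}
Consider the random potential $\sum_j\xi_j\varphi_j$, with independent coefficients uniformly distributed in $[0,s^{r+d+1}]$. Its $C^r$ norm is at most $Cs$. Let $V_1$ be such a potential for $(s,t_*)=(\rho,0)$, let $V_2$ be an independent one for $(s,t_*)=(\sigma,t_0)$, and put $V=V_1+V_2$. We take $\sigma<\eps/(20J)$ so small that $\|V\|_{C^r}<\eps$ for $\rho\le\sigma$, and that $20\sigma$ is less than the distance from $B'$ to the complement of $B$. From now on, actions refer to $L+V$.

Finally, put $\tau=\rho^m$. Choose an integer $T$, with $S<T\le C\tau^{-d}$, such that among any $T$ points of $M$ two are within distance $\tau$.

\medbreak
\emph{Step 1. Closing the tails.} Let $\gamma$ be admissible for the class $c$. There are integers $n_1<n_2$ in $[-S-T-1,-S-1]$ with $\dist(\pi\gamma(n_1),\pi\gamma(n_2))\le\tau$. Bend $\pi\gamma|_{[n_2,n_2+1]}$ so that it starts at $\pi\gamma(n_1)$. The result has the same endpoints as the semi-static arc $\pi\gamma|_{[n_1,n_2+1]}$. Comparing their actions gives $e_c(\gamma|_{[n_1,n_2]})\le C\tau$. Now bend the end of $\pi\gamma|_{[n_1,n_2]}$ to obtain a closed curve $\lambda^-(\gamma)$ in $M$. It has speed at most $S+1$, and
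\[
e_c(\lambda^-(\gamma))\le C_0\tau
\]
for a constant $C_0$. We call \emph{$c$-cheap} any closed curve in $M$ with these two properties.

The curve $\lambda^-(\gamma)$ has duration at most $T$. Its points at integer times are among the $\pi\gamma(n)$, $n_1\le n\le n_2$, and its trace is within $C\tau$ of the complement of $B$. The other tail gives a closed curve $\lambda^+(\gamma)$ in the same way.

\medbreak
\emph{Step 2. There are few cheap curves.} Call two closed curves \emph{far} if the points of the one at integer times are at distance more than $10\rho$ from those of the other. We claim that, outside an event of probability at most $C\rho$, no class $\|c\|\le S$ has $b+2$ pairwise far $c$-cheap curves.

We condition on $V_2$ and use the functions $\varphi_j$ of $V_1$. Let $\Cc$ be the set of the closed curves in $M$ of speed at most $S+1$. Let $w_j$ be the time average of $\varphi_j$. For $(c',E')$ in a $\tau$-dense subset of $\Lambda$ with at most $C\tau^{-b}$ points, let $f_\xi$ be $e_{c',E'}$ divided by the duration.

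Suppose that $b+2$ curves as above exist, and take $(c',E')$ within $\tau$ of $(c,\alpha(c))$. Since $e_c\ge0$ on $\Cc$, each of these curves minimizes $f_\xi$ up to $C\tau$. Each of them is within $\rho$ of some $z_j$ for a proportion at least $\rho^d/C$ of its integer times, so that $w_j\ge\rho^{d+1}/C$ by (a). By (b), this $w_j$ vanishes on the other curves. Lemma \ref{lem:isolation} bounds the probability by
\[
C\tau^{-b}\,\rho^{-d(b+2)}\bigl(\tau\rho^{-r-2d-2}\bigr)^{b+1}=C\rho .
\]
In the rest of the proof we assume that $V$ is outside this event.

\medbreak
\emph{Step 3. Reduction to curves of bounded duration.} Suppose that some $Z(V,c)$ contains a connected set of diameter at least $\eps$. Then there are $J$ admissible curves $\gamma_i$ whose points $\pi\gamma_i(t_0)$ are at mutual distance at least $\eps/J>20\sigma$.

By Step 2, a maximal pairwise far subfamily of the $\lambda^-(\gamma_i)$ has at most $b+1$ elements, and the same holds for the $\lambda^+(\gamma_i)$. Hence there are two of these closed curves, $\lambda^-$ and $\lambda^+$, and a set $I$ of $(4S+3)k$ indices, such that $\lambda^\pm(\gamma_i)$ is not far from $\lambda^\pm$ for $i\in I$. For $i\in I$ we thus have integers $s_i^\pm$, with $S<\pm s_i^\pm\le S+T+1$, and points $y_i^\pm$ of $\lambda^\pm$ at integer times, such that
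\[
\dist\bigl(\pi\gamma_i(s_i^\pm),y_i^\pm\bigr)\le10\rho .
\]
Let $y^\pm$ be the base point of $\lambda^\pm$. We define $\zeta_i$ as the concatenation of
\begin{itemize}
\item[-] the arc of $\lambda^-$ from $y^-$ to $y_i^-$;
\item[-] the arc $\pi\gamma_i|_{[s_i^-,s_i^+]}$, bent so as to join $y_i^-$ to $y_i^+$;
\item[-] the arc of $\lambda^+$ from $y_i^+$ to $y^+$.
\end{itemize}
We parametrize it and lift it to $\hM$ so that $\zeta_i=\gamma_i$ on $[-S,S]$.

Choose points $z^\pm$ of the $\rho$-dense set within $\rho$ of $y^\pm$. Let $\Cc(z^-,z^+)$ be the set of the curves passing through $O$, with domain in $[-3T,3T]$ and speed at most $S+1$, whose endpoints project within $\rho$ of $z^-$ and $z^+$. This set is determined by $z^\pm$, independently of $V$, and it contains the $\zeta_i$. We claim that
\begin{equation}\label{eq:almost}
e_c(\zeta_i)\le e_c(\zeta)+C\rho\qquad\text{for all }\zeta\in\Cc(z^-,z^+),\ i\in I .
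\end{equation}
Indeed, bend $\zeta$ so that its endpoints project to $y^\pm$. Add before it the arc $\mu^-$ of $\lambda^-$ from $y_i^-$ to $y^-$, and after it the arc $\mu^+$ of $\lambda^+$ from $y^+$ to $y_i^+$; these are the arcs complementary to those used in $\zeta_i$. Bend once more so that the endpoints project to $\pi\gamma_i(s_i^\pm)$. The resulting curve still passes through $O$. Therefore
\[
e_c\bigl(\gamma_i|_{[s_i^-,s_i^+]}\bigr)\le e_c(\mu^-)+e_c(\zeta)+e_c(\mu^+)+C\rho ,
\]
and so $e_c(\zeta_i)\le e_c(\lambda^-)+e_c(\zeta)+e_c(\lambda^+)+C\rho$. Since $\lambda^\pm$ are cheap, this proves \eqref{eq:almost}.

\medbreak
\emph{Step 4. Conclusion.} We now condition on $V_1$ and use the points $z_j$ and the functions $\varphi_j$ of $V_2$. Let $w_j$ be the integral of $\varphi_j$ along a curve. For $i\in I$, choose $j_i$ such that $z_{j_i}$ is within $\sigma$ of $\pi\gamma_i(t_0)$. By (a), $w_{j_i}(\zeta_i)\ge\sigma/(S+1)$.

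Outside $[-S,S]$, the trace of $\zeta_i$ is within $C\rho$ of the complement of $B$. For small $\rho$, all the $\varphi_{j_l}$ vanish there. On $[-S,S]$, by (b) and the separation of the points $\pi\gamma_l(t_0)$, at most $2S+1$ of the $\varphi_{j_l}$ are not identically zero along $\zeta_i$. Draw an arrow from $i$ to $l\ne i$ when $w_{j_l}(\zeta_i)\ne0$. Every subgraph of this graph has a vertex with at most $4S+2$ neighbors. Selecting such a vertex, deleting it together with its neighbors, and repeating, we obtain $k$ indices with no arrow between them.

Take $(c',E')$ within $\rho/T$ of $(c,\alpha(c))$, in a fixed $(\rho/T)$-dense subset of $\Lambda$ with at most $C(T/\rho)^b$ points. By \eqref{eq:almost}, the $k$ selected curves minimize $e_{c',E'}$ on $\Cc(z^-,z^+)$ up to $C\rho$. There are at most $C\rho^{-2d}$ choices of $z^\pm$. By Lemma \ref{lem:isolation}, the probability that such a configuration exists is at most
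\[
C_\sigma\,(T/\rho)^b\,\rho^{-2d}\,\rho^{k-1}\le C'_\sigma\,\rho ,
\]
where the constants now depend on $\sigma$. For small $\rho$, this event and the one of Step 2 have total probability less than one. Any $V$ outside both of them has the required property.
\end{proof}

\subsection{The Baire argument}\label{sub:baire}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Fix the data. If $(V_n,c_n)\to(V,c)$ and $\gamma_n$ is admissible for $(V_n,c_n)$, a subsequence converges in $C^1$ on compact intervals, because the $\gamma_n$ are solutions with bounded initial conditions. The limit is admissible for $(V,c)$. Indeed, $\alpha$ is continuous in $(V,c)$, and a competitor for the limit can be bent into a competitor for $\gamma_n$. Thus $Z(V,c)$ is compact and upper semicontinuous in $(V,c)$.

A Hausdorff limit of compact connected sets is connected. So the potentials for which no $Z(V,c)$ with $\|c\|\le S$ contains a connected set of diameter at least $1/n$ form an open set. This set is dense by Lemma \ref{lem:dense}, applied to the Lagrangians $L+V_0$. We intersect these sets over all $n$ and over all the data whose open sets belong to fixed countable bases. For $V$ in the resulting residual set, all the corresponding $Z(V,c)$ are totally disconnected.

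Let $\gamma$ be a local $c$-minimizer with $\pi\gamma(t_0)\notin\A_{t_0}(c)$. By Remark \ref{rem:local} and (W4), its speed is bounded and its trace approaches $\A(c)$ as $t\to\pm\infty$. Hence it is admissible for one of our countably many data, with $S\ge\|c\|$. The set in the statement is therefore contained in a countable union of totally disconnected compact sets.
\end{proof}

\section{The Aubry set seen from infinity}\label{sec:infinity}

Throughout this section we assume that $\Gamma$ is non-elementary hyperbolic. We fix a supercritical class $c$ with finitely many ergodic minimizing measures and \emph{exactly one} static class. Our aim is to find a local minimum of the action away from the Aubry set.

\subsection{Chains of bounded action}

Fix $y\in\A_0(c)$. A \emph{chain} is a sequence $x=(x_n)\in\hM^\Z$; the space of chains carries the product topology. We put
\[
\Phi_{s,s'}(x)=h(y,x_s)+\sum_{n=s}^{s'-1}a_c(x_n,x_{n+1})+h(x_{s'},y),\qquad
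\Phi(x)=\sup_{s<s'}\Phi_{s,s'}(x),
\]
and $\Phi_S=\Phi_{-S,S}$, which we regard as a function on $\hM^{2S+1}$. By (W3), $\Phi_{s,s'}$ is non-negative and does not decrease when $[s,s']$ grows. Moreover, every finite sequence $(x_s,\dots,x_{s'})$ extends, by lifts of calibrated rays, to a chain with $\Phi=\Phi_{s,s'}$. We call this a \emph{calibrated extension}.

The function $\Phi$ is lower semicontinuous. It is invariant under the shift and under $\Gamma$. Let $\Omega_K=\{\Phi\le K\}$. The numbers
\[
\delta_n(x)=h(y,x_n)+a_c(x_n,x_{n+1})-h(y,x_{n+1})
\]
are non-negative, and their sum is at most $\Phi(x)$. If they all vanish, the chain comes from a semi-static curve. By (W5), the chains with this property are exactly those of $\Omega_0$, and are exactly the lifts of the orbits in $\Aa(c)$, sampled at integer times.

\medbreak
The space $\hM$ is proper, geodesic and Gromov-hyperbolic. We use the following standard facts \cite{BH99,GH90}. Fix $o\in\hM$, and write $(\cdot|\cdot)_p$ for the Gromov product based at $p$. The boundary $\partial\hM$ is compact, and has a metric comparable to $q^{(\cdot|\cdot)_o}$ for some $q\in(0,1)$. Since $\Gamma$ is non-elementary, all its orbits in $\partial\hM$ are dense. Let $\partial^2\hM$ be the set of the ordered pairs of distinct boundary points. A quasi-geodesic $x$ has a pair of ends $\partial x=(\partial^-x,\partial^+x)\in\partial^2\hM$. Among quasi-geodesics with fixed constants:
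\begin{itemize}
\item[-] $\partial x$ depends continuously on $x$;
\item[-] $x$ is at uniformly bounded Hausdorff distance from any geodesic with the same ends;
\item[-] those with ends in a given compact subset of $\partial^2\hM$ all meet a fixed ball.
\end{itemize}

\begin{lemma}\label{lem:chains}
Let $K\ge0$.
\begin{itemize}
\item[(i)] The chains in $\Omega_K$ are quasi-geodesics with uniform constants. The set $\Omega_{K,D}=\{x\in\Omega_K:\dist(o,x_0)\le D\}$ is compact for every $D$.
\item[(ii)] There are no $x,x'\in\Omega_K$ with $\partial^-x=\partial^+x'$ and $\partial^+x=\partial^-x'$.
\item[(iii)] There are finitely many chains $\beta^1,\dots,\beta^l\in\Omega_0$ with the following property. For every $x\in\Omega_K$ there are $i$, integers $n_j\to+\infty$ and elements $g_j\in\Gamma$ such that the chains $(g_j^{-1}x_{n_j+n})_{n\in\Z}$ converge to $\beta^i$. The same holds with $n_j\to-\infty$.
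\end{itemize}
\end{lemma}

\begin{proof}
Join consecutive points of $x\in\Omega_K$ by minimizers. Since $h$ is bounded, every arc of the resulting curve has action $e_c\le C$. In particular the steps $\dist(x_n,x_{n+1})$ are bounded, which gives the compactness. The arc from $x_s$ to $x_{s'}$ can be closed up in $\hM$ by a geodesic of action at most $C(\dist(x_s,x_{s'})+1)$. Since $c$ is supercritical, \eqref{eq:super} gives $s'-s\le C(\dist(x_s,x_{s'})+1)$. This proves (i).

Two chains as in (ii) would be at bounded Hausdorff distance and run in opposite directions. Going out along one and back along the other would give closed curves in $\hM$ of bounded action and arbitrarily long duration, contrary to \eqref{eq:super}.

For (iii), note that $\Omega_K/\Gamma$ is compact and that $\delta_n(x)\to0$ as $|n|\to\infty$. So the $\omega$-limit set of $x$ under the shift is a compact invariant subset of $\Omega_0/\Gamma$. By (W1), this last space is the section of $\Aa(c)$ at time zero, with the time-one map. The limit set therefore contains the support of an ergodic minimizing measure. It suffices to choose one $\beta^i$ above each of these finitely many supports. The same argument applies in negative time.
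\end{proof}

\subsection{The ends are totally disconnected}

We first show that every continuum contains points which are badly approximable by a sparse sequence of sets. The argument is related to those of Schmidt \cite{Sch66} and Ma\~n\'e \cite{Mane79}.

\begin{lemma}\label{lem:bad}
Let $P_n$, $n\in\N$, be subsets of a metric space such that every ball of radius $q^n$ contains at most $J$ points of $P_n$, where $J\ge1$. Then every compact connected set $Z$ with more than one point contains a point $\eta$ such that
\[
\liminf_{n\to\infty}\,q^{-n}\dist(\eta,P_n)>0 .
\]
\end{lemma}

\begin{proof}
We recall that, if a compact connected set is not contained in a closed ball of radius $r$ centered at one of its points $z$, then the component of $z$ in its intersection with the ball reaches the boundary sphere. This component has diameter between $r$ and $2r$.

Choose $N$ with $q^N\le1/(4JN)$, and put $r_j=q^{jN}/4$. We construct nested compact connected sets $Z_j\subset Z$ of diameter between $r_j$ and $2r_j$, starting from a large value of $j$.

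Given $Z_j$, let $P$ be the union of the $P_n$ with $(j-1)N<n\le jN$. At most $JN$ points of $P$ lie within $r_j$ of $Z_j$. Being connected, $Z_j$ contains $JN+1$ points at mutual distance at least $r_j/(JN)$. One of them, say $z$, is at distance at least $r_j/(2JN)\ge2r_{j+1}$ from $P$. Let $Z_{j+1}$ be the component of $z$ in $Z_j\cap\bar B(z,r_{j+1})$. For $n$ in the above range,
\[
\dist(Z_{j+1},P_n)\ge r_{j+1}\ge q^{n+2N}/4 .
\]
The common point of the $Z_j$ has the required property.
\end{proof}

\begin{proposition}\label{prop:ends}
For all $K$ and $D$, the compact sets $\partial^+\Omega_{K,D}$ and $\partial^-\Omega_{K,D}$ are totally disconnected.
\end{proposition}

\begin{proof}
We treat $\partial^+$, the other case being symmetric. Let $x\in\Omega_{K,D}$ and $\eta=\partial^+x$. Take $i,n_j,g_j$ as in Lemma \ref{lem:chains}(iii), and put $p_j=g_jo$ and $\eta_j=g_j\partial^+\beta^i$. By the continuity of the ends, $g_j^{-1}\eta\to\partial^+\beta^i$; in other words, $(\eta|\eta_j)_{p_j}\to\infty$.

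For large $j$, the point $p_j$ is at uniformly bounded distance from $x_{n_j}$, hence from a geodesic ray from $o$ to $\eta$. Thus $(o|\eta)_{p_j}$ is uniformly bounded. By hyperbolicity, $(o|\eta_j)_{p_j}\le R$ for large $j$, with $R$ independent of $x\in\Omega_{K,D}$. The identity
\[
(z|z')_o=(z|z')_p+\dist(o,p)-(o|z)_p-(o|z')_p
\]
holds in $\hM$, and extends to the boundary up to a bounded error. It follows that
\begin{equation}\label{eq:well}
(\eta|\eta_j)_o-\dist(o,p_j)\to\infty .
\end{equation}

Now let
\[
P_n=\bigl\{g\,\partial^+\beta^i:\ 1\le i\le l,\ g\in\Gamma,\ n\le\dist(o,go)<n+1,\ (o|g\,\partial^+\beta^i)_{go}\le R\bigr\}.
\]
For such a $g$, the point $go$ is at bounded distance from the point at time $n$ of a ray from $o$ to $g\,\partial^+\beta^i$. Rays from $o$ to the points of a ball of radius $q^n$ are at bounded distance from each other at time $n$. So the points $go$ which contribute to such a ball lie in a set of bounded diameter, and their number is bounded independently of $n$. Hence Lemma \ref{lem:bad} applies to the sets $P_n$.

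On the other hand, $\dist(o,p_j)\to\infty$, so \eqref{eq:well} shows that
\[
\liminf_{n\to\infty} q^{-n}\dist(\eta,P_n)=0\qquad\text{for every }\eta\in\partial^+\Omega_{K,D}.
\]
All the components of this set are therefore points.
\end{proof}

\subsection{A locally minimizing homoclinic orbit}

\begin{proposition}\label{prop:homoclinic}
There are $S\ge1$ and an open set $O\subset\hM^{2S+1}$ on which $\Phi_S$ attains a minimum value $\kappa$, with the following properties. If $x\in\Omega_{\kappa+1}$ and $(x_n)_{|n|\le S}\in O$, then:
\begin{itemize}
\item[(i)] every chain with the same ends as $x$ has $\Phi\ge\kappa$;
\item[(ii)] no curve $\gamma\colon\R\to\hM$ with $\gamma(n)=x_n$ for all $n$ has its trace contained in $\A(c)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $Y\subset\partial^2\hM$ is compact, then every chain in $\Omega_K$ with ends in $Y$ has a shift in $\Omega_{K,D}$, for some $D=D(K,Y)$. Hence $\partial\Omega_K\cap Y$ is compact, and it is totally disconnected by Proposition \ref{prop:ends}. Here $\partial\Omega_K$ denotes the set of the pairs of ends of the chains in $\Omega_K$. In particular, $\partial\Omega_0$ is closed in $\partial^2\hM$. It is a proper subset by Lemma \ref{lem:chains}(ii).

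Let $\beta\in\Omega_0$ and $g,g'\in\Gamma$. The chain equal to $g\beta_n$ for $n\le0$ and to $g'\beta_n$ for $n>0$ has finite $\Phi$, and its ends are $(g\,\partial^-\beta,g'\partial^+\beta)$. These pairs are dense, because the orbits of $\Gamma$ in $\partial\hM$ are dense. So there is a chain $\bar x$ with $\Phi(\bar x)<\infty$ and $\partial\bar x\notin\partial\Omega_0$.

Put $K=\Phi(\bar x)+1$, and let $Y$ be a compact neighborhood of $\partial\bar x$ in $\partial^2\hM\setminus\partial\Omega_0$. The totally disconnected compact set $\partial\Omega_K\cap Y$ has an open and closed subset $Y_0$ which contains $\partial\bar x$ and lies in the interior of $Y$. Then
\[
\W=\{x\in\Omega_K:\partial x\in Y_0\}
\]
is open and closed in $\Omega_K$. It is shift-invariant, and each of its elements has a shift in a fixed compact set. Hence $\Phi$ attains its minimum $\kappa\le K-1$ on $\W$, at some chain $x^*$.

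Since $\W$ is open in $\Omega_K$, there are $S$ and an open neighborhood $O$ of $(x^*_n)_{|n|\le S}$ such that every chain $x\in\Omega_K$ with $(x_n)_{|n|\le S}\in O$ belongs to $\W$. Applying this to calibrated extensions, we get $\Phi_S\ge\kappa$ on $O$. As $\Phi_S(x^*)\le\Phi(x^*)=\kappa$, the minimum of $\Phi_S$ on $O$ is $\kappa$. A chain $x$ as in the statement belongs to $\W$, and (i) follows.

Suppose that $\gamma$ contradicts (ii). By (W1), for each $t$ there is a unique lift of a solution in $\Aa(c)$ which passes through $\gamma(t)$ at time $t$. The corresponding chain $\beta(t)\in\Omega_0$ depends continuously on $t$. By Proposition \ref{prop:ends}, its ends do not depend on $t$. Since $x_n$ is a point of $\beta(n)$, the chain $x$ stays at bounded distance from a geodesic with these ends. So $\partial x$ is either $\partial\beta(0)$ or the reversed pair. The first case is excluded by the choice of $Y$, and the second by Lemma \ref{lem:chains}(ii).
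\end{proof}

Property (ii) is what allows us to act on this homoclinic orbit by a potential, which does not see velocities.

\section{The Arnold mechanism}\label{sec:mechanism}

In Subsection \ref{sub:basic} we give a variational criterion for a class to be interior to its forcing class. We verify it when there are several static classes in Subsection \ref{sub:several}; these two subsections are a variant of \cite[Section 9]{Ber08}, with a control on the speed. The case of one static class is treated in Subsection \ref{sub:one}.

\subsection{The basic step}\label{sub:basic}

\begin{definition}\label{def:gate}
Let $w$ be a $c$-weak KAM solution. A \emph{gate} for $w$ consists of an integer $n\ge0$ and non-empty compact sets $Q\subset\hM^{n+1}$ and $U\subset M$ such that:
\begin{itemize}
\item[(i)] the first coordinate $x_0$ of the points of $Q$ stays in a simply connected open set;
\item[(ii)] for every $z\in M$, all the minimum points on $Q\times U$ of
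\[
F_z(x_0,\dots,x_n,x')=w(x_0)+\sum_{i=0}^{n-1}a_c(x_i,x_{i+1})+h(x_n,x')+h(x',z)
\]
lie in the interior of $Q\times U$;
\item[(iii)] if $n>0$, every solution obtained by joining the coordinates of a point of $Q$ by minimizers of duration one has speed at least $\nu(\alpha(c))$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:basic}
Suppose that every $c$-weak KAM solution has a gate. Then $c$ has a neighborhood $W$ such that $c'\vdash_{\nu(\alpha(c))}c''$ for all $c',c''\in W$.
\end{lemma}

\begin{proof}
By compactness, (ii) persists under uniformly small perturbations of the functions $F_z$. The weak KAM solutions form a compact set modulo constants. Hence there are finitely many gates and $\eps>0$ with the following property: for every weak KAM solution $w$, one of these gates satisfies (ii) for all the functions within $\eps$ of $F_z$.

Let $0<\eps'<1$ be small compared with $\eps$. By \eqref{eq:peierls} we can choose $2\le N<N'$, and then a neighborhood $W$ of $c$, such that for $c'\in W$ the function
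\[
k_{c'}=\min_{N\le j\le N'}\bigl(A^j_{c'}+j\alpha(c)\bigr)
\]
is within $\eps'$ of $h$, and such that
\begin{equation}\label{eq:lower}
A^j_{c'}+j\alpha(c)\ge h-1\qquad\text{for }N-1\le j\le N' .
\end{equation}

Let $c',c''\in W$, and let $\G_{c',u}$ be a pseudograph. Take the gate attached to $w=\min_x\{u(x)+h(x,\cdot)\}$. By (i), the form $c'-c''$ has a primitive $\psi$ near the set of the points $x_0$, and we can choose it uniformly small on this set if $W$ is small. Let $v(z)$ be the minimum of
\[
u(x)+k_{c'}(x,x_0)+\psi(x_0)+\sum_{i=0}^{n-1}a_{c''}(x_i,x_{i+1})+k_{c''}(x_n,x')+k_{c''}(x',z)
\]
over $x\in M$, $(x_0,\dots,x_n)\in Q$ and $x'\in U$. The function $v$ is semiconcave. After minimizing over $x$, the expression is within $\eps$ of $F_z$, provided that $\eps'$ and $W$ are small enough. So all its minimum points are interior.

Fix a minimum point, and concatenate in $M$ minimizers realizing the successive terms. There is no corner at $x_1,\dots,x_n,x'$. At $x_0$, the incoming and outgoing momenta $p^-$ and $p^+$ satisfy
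\[
(p^--c')+d\psi+(c''-p^+)=0,
\]
so there is no corner there either. Thus the concatenation is a solution. Since $u$ is semiconcave, it is differentiable at $x$, and the initial momentum is $c'_x+du_x$.

The final points in $T^*M$ of all the solutions obtained in this way form a compact set. This set contains $(z,c''_z+dv_z)$ whenever $dv_z$ exists, so it contains $\overline{\G_{c'',v}}$. The durations are bounded independently of $u$.

It remains to check the speed. On the part from $x_0$ to $x_n$ it is at least $\nu(\alpha(c))$ by (iii). Each of the three other parts has duration in $[N,N']$, and its action is at most $h+1$. If its speed were smaller at some time, Lemma \ref{lem:speed} would shorten it by one unit of time to a curve of action at most $h-3$. This contradicts \eqref{eq:lower}.
\end{proof}

From now on we assume that the Lagrangian satisfies the conclusions of Theorem \ref{thm:BC} and Proposition \ref{prop:generic}.

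\subsection{Several static classes}\label{sub:several}

\begin{proposition}\label{prop:several}
If $c$ has at least two static classes, every $c$-weak KAM solution has a gate.
\end{proposition}

\begin{proof}
Choose a point $y_i$ in each of the finitely many static classes. For a weak KAM solution $f$, write $y_i\preceq_fy_j$ if $f(y_j)=f(y_i)+h(y_i,y_j)$. This is a partial order. If $y_j$ is minimal for it, then
\begin{equation}\label{eq:source}
f=f(y_j)+h(y_j,\cdot)\quad\text{near the class of }y_j .
\end{equation}
Indeed, $f=\min_i\{f(y_i)+h(y_i,\cdot)\}$ by (W2), and on the class of $y_j$ all the other terms are strictly larger.

Let $w$ be a weak KAM solution, and let $y$ be minimal for $\preceq_w$. We may assume $w(y)=0$. By (W6) and \eqref{eq:source}, there are a point $\bar x\notin\A_0(c)$, near which $w=h(y,\cdot)$, and a representative $y''$ such that
\[
h(y,\bar x)+h(\bar x,y'')=h(y,y'').
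\]
By Proposition \ref{prop:generic} and Lemma \ref{lem:top}, $\bar x$ has a compact neighborhood $Q$, contained in a small ball where $w=h(y,\cdot)$, whose boundary misses $\Nn_0(c)$. We take $n=0$ and identify $Q$ with one of its lifts.

The weak KAM solution $f=\min_{x\in Q}\{w(x)+h(x,\cdot)\}$ satisfies $f\ge h(y,\cdot)$, with equality at $y''$. Let $y'\preceq_fy''$ be minimal for $\preceq_f$. From
\[
h(y,y'')\le h(y,y')+h(y',y'')\le f(y')+h(y',y'')=f(y'')=h(y,y'')
\]
we get $f(y')=h(y,y')$. By (W4), the points $x\in Q$ which realize $f(y')$ belong to $\Nn_0(c)$, so they are interior to $Q$. The same points realize $f(x')$ for every $x'$ in the class of $y'$. Hence, for $x'$ in a neighborhood of this class, all the points realizing $f(x')$ are interior to $Q$, and $f(x')=f(y')+h(y',x')$ by \eqref{eq:source}. By Lemma \ref{lem:top}, this neighborhood contains a compact neighborhood $U$ of the class whose boundary misses $\Nn_0(c)$.

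Let $(x_0,x')$ be a minimum point of $F_z$ on $Q\times U$. Then $x_0$ realizes $f(x')$, so it is interior. Moreover, $x'$ minimizes $h(y',\cdot)+h(\cdot,z)$ on $U$, and this minimum is $h(y',z)$. Choose $y_i$ with $h(x',z)=h(x',y_i)+h(y_i,z)$. Then
\[
h(y',x')+h(x',y_i)=h(y',z)-h(y_i,z)\le h(y',y_i).
\]
So $x'\in\Nn_0(c)$ by (W4), and $x'$ is interior to $U$.
\end{proof}

\subsection{One static class}\label{sub:one}

\begin{proposition}\label{prop:one}
Assume that $\Gamma$ is non-elementary hyperbolic. If $c$ is supercritical and has one static class, every $c$-weak KAM solution has a gate.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:infinity}, and take $S,O,\kappa$ from Proposition \ref{prop:homoclinic}. Let $Z=\{x\in O:\Phi_S(x)=\kappa\}$. For $x\in Z$, join the coordinates of $x$ by minimizers and extend by lifts of calibrated rays. This gives a curve $\gamma_x\colon\R\to\hM$ with
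\[
h(y,\gamma_x(s))+e_c(\gamma_x|_{[s,s']})+h(\gamma_x(s'),y)=\kappa\qquad\text{for }s\le-S,\ s'\ge S.
\]
By (W3), the same expression is at least $\kappa$ for every curve passing through $O$. Hence $\gamma_x$ is a $(c,O)$-minimizer. In particular it is a solution, whatever minimizers and rays were chosen. It follows that these choices are unique, and by compactness that $\gamma_x$ depends continuously on $x\in Z$.

Fix $x^*\in Z$. By Proposition \ref{prop:homoclinic}(ii), the trace of $\gamma_{x^*}$ leaves $\A(c)$. So there are an open interval $I$ and a compact neighborhood $O_1\subset O$ of $x^*$ such that $\pi\gamma_x(t)\notin\A_t(c)$ for all $t\in I$ and $x\in Z\cap O_1$. By Proposition \ref{prop:generic}, on a connected subset of $Z\cap O_1$ the point $\gamma_x(t)$ is independent of $x$ for each rational $t\in I$. Two solutions which agree on $I$ coincide. Thus $Z\cap O_1$ is totally disconnected.

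By Lemma \ref{lem:top}, $x^*$ has a compact neighborhood $Q\subset O_1$ whose boundary misses $Z$. We choose it so small that Definition \ref{def:gate}(i) holds and that $\Phi_S\le\kappa+1$ on $Q$. We take $n=2S$ and $U=M$.

Since there is one static class, (W2) gives $w=h(y,\cdot)$ up to a constant, and $h(x,x')=h(x,y)+h(y,x')$. Thus $F_z$ is the sum of $\Phi_S$ and of a function of $x'$ alone. Its minimum points lie in $Z\times M$, so they are interior. This is Definition \ref{def:gate}(ii).

Finally, suppose that a solution associated with a point of $Q$ has speed less than $\nu(\alpha(c))$ at some time. Shorten it by Lemma \ref{lem:speed}, and extend both curves by the same calibrated rays. We obtain two chains with the same ends, the first with $\Phi\le\kappa+1$ and the second with $\Phi\le\kappa-3$. This contradicts Proposition \ref{prop:homoclinic}(i), and proves Definition \ref{def:gate}(iii).
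\end{proof}

\subsection{A general theorem and its applications}

We can now state Theorem \ref{thm:local} in a more precise form.

\begin{theorem}\label{thm:general}
Let $\hM\to M$ be a normal covering whose deck group is non-elementary hyperbolic, and let $H$ be a Tonelli Hamiltonian. For generic $V$, every supercritical class $c$ has a neighborhood $W$ in $H^1(M,\R)$ such that
\[
c'\vdash_{\nu(\alpha(c))}c''\qquad\text{for all }c',c''\in W .
\]
\end{theorem}

\begin{proof}
Take $V$ in the intersection of the residual sets of Theorem \ref{thm:BC} and Proposition \ref{prop:generic}. By Propositions \ref{prop:several} and \ref{prop:one}, applied to $L+V$, every $c$-weak KAM solution has a gate. Lemma \ref{lem:basic} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\hM$ be the universal covering. Its deck group is not virtually cyclic, since $\dim H^1(M,\R)\ge2$. Every closed form is exact on $\hM$, so $\hat\alpha$ is a constant, and this constant is at most $\min\alpha$. All the classes in $\mathcal U$ are therefore supercritical. By Theorem \ref{thm:general}, the forcing classes meet $\mathcal U$ in open sets. The set $\mathcal U$ is connected, being the complement of a compact convex set in dimension at least two. Hence it lies in one forcing class, and Proposition \ref{prop:diffusion} applies.
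\end{proof}

\begin{remark}
If the critical value of the universal covering is strictly less than $\min\alpha$, the same proof shows that $H^1(M,\R)$ is a single forcing class.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:escape}]
Let $\hM$ be the covering associated with the quotient $\Gamma$, and take $V$ as in Theorem \ref{thm:general}. Since $\Gamma$ has infinite abelianization, some class $\bar c\ne0$ is exact on $\hM$. Then $\hat\alpha(s\bar c)$ does not depend on $s$, while $\alpha(s\bar c)\to\infty$ as $s\to\infty$. So the classes $s\bar c$ are supercritical for all $s\ge s_0$, for some $s_0$.

Cover each segment $\{s\bar c:s_0+j\le s\le s_0+j+1\}$ by finitely many of the neighborhoods which Theorem \ref{thm:general} attaches to its points. Subdividing the segments finely enough, we obtain a sequence of classes $c_i$ along the half-line such that $c_i\vdash_{\nu_i}c_{i+1}$ and $\nu_i\to\infty$. Proposition \ref{prop:escape} gives the required orbit.
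\end{proof}

\end{document}
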